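# Spherical varieties over the integers and in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of Chevalley's existence and isomorphism theorems for spherical varieties. Every complex spherical homogeneous space, and every wonderful variety, has a smooth model over ℤ[1/2] whose fibres all have the same Luna invariants. We also invert 3 if the group has a factor G₂. At the remaining primes, Luna's classification holds for all spherical homogeneous spaces without Frobenius twists, and all their embeddings are globally F-regular.

## 1. Introduction

Let $G$ be a split reductive group over $\mathbb Z$, with Borel subgroup $B=TU$, opposite unipotent group $U^-$ and simple roots $S$. Let $G'$ be the simply connected cover of its derived group, with fundamental weights $\varpi_\alpha$. The letter $k$ denotes an algebraically closed field.

A homogeneous space $X=G/H$ over $k$, where $H$ is any closed subgroup scheme, is *spherical* if $B$ has an open orbit $X^\circ$. Its *datum* consists of:

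- the lattice $\Xi$ of weights of $B$-eigenfunctions in $k(X)$;
- the set $\Sigma$ of primitive vectors of $\Xi$ on the extremal rays of $\{\gamma:\langle\mathcal V,\gamma\rangle\le0\}$, where $\mathcal V$ is the cone of $G$-invariant valuations;
- the set $\Delta$ of colours, that is, $B$-stable prime divisors. A colour $D$ carries its valuation $\rho_D\in\operatorname{Hom}(\Xi,\mathbb Z)$ and the weight $\omega_D$ of the canonical section $s_D$ of the $G'$-linearized bundle $\mathcal O(D)$.

We call the data of complex spherical homogeneous spaces *Luna data*.

### Previous results

Over $\mathbb C$, the datum determines $X$ (Losev [Lo]), and Luna data are characterized by explicit axioms (Luna, Bravi–Pezzini, Cupit-Foutou [Lu, BP, CF]). Borovoi and Gagliardi [BG] determined when equivariant models exist over fields of characteristic zero.

Spreading out their models gives models over $\mathbb Z[1/n]$ for an unspecified $n$. Likewise, Brion and Inamdar [BI] proved Frobenius splitting for sufficiently large primes. Control of the primes was available for special classes:

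- toric varieties, flag varieties and group compactifications (see [Li]);
- symmetric varieties in odd characteristic [DS, BS1, BS2] and their parabolic inductions [Ta];
- connected reductive spherical subgroups, listed in every characteristic by Knop and Röhrle [KR].

Knop [K1, K2] developed the invariants in positive characteristic and classified the spaces of rank one. To my knowledge, no general existence or uniqueness theorem was known in any given positive characteristic; compare [We]. Models over rings are also needed in the relative Langlands program [BSV].

### New results

Put $N_G=6$ if $G$ has a factor $G_2$, and $N_G=2$ otherwise. Given a Luna datum $\mathscr L$, put $N=1$ if $G$ is simply laced and $\Sigma\cap2S=\emptyset$, and $N=N_G$ otherwise. Let $R=\mathbb Z[1/N]$.

**Theorem A.** *Let $\mathscr L$ be a Luna datum.*

1. *There is a flat closed subgroup scheme $\mathcal H\subset G_R$ such that $\mathcal X=G_R/\mathcal H$ is smooth and quasi-projective, and every geometric fibre $\mathcal X_k$ is spherical with datum $\mathscr L$.*
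2. *Up to isomorphism, $\mathcal X_k$ is the only spherical homogeneous space over $k$ with datum $\mathscr L$.*
3. *For each fan $\mathcal F$ supported in $\mathcal V$ there is a flat $G_R$-scheme $\mathcal X_{\mathcal F}\supset\mathcal X$ whose geometric fibres are the toroidal embeddings with fan $\mathcal F$. Every complex wonderful variety has a smooth projective model over $R$ with wonderful fibres.*

In characteristic $p>0$, call $X$ *restricted* if $\langle\omega_D,\alpha^\vee\rangle<p$ for all $D\in\Delta$ and $\alpha\in S$.

**Theorem B.** *Let $\operatorname{char}k=p\nmid N_G$. Taking the datum is a bijection from isomorphism classes of restricted spherical homogeneous spaces over $k$ to Luna data. The conjugacy classes of smooth subgroups $H$ with $\mathfrak g=\mathfrak h+\mathfrak b$ for some Borel subgroup correspond exactly to the data for which $X^*(T)/\Xi$ has no $p$-torsion.*

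**Theorem C.** *Let $\mathcal X$ be as in Theorem A.*

1. *In positive characteristic, every normal equivariant embedding of $\mathcal X_k$ is globally F-regular, and in particular Frobenius split.*
2. *Every affine spherical embedding of $\mathcal X_{\mathbb C}$ has a flat affine model of finite type over $R$ whose geometric fibres are normal embeddings of $\mathcal X_k$ with the same weight monoid. Their coordinate rings have good filtrations.*

**Theorem D.** *Let $k_0$ be any field in which $N\ne0$, and let $G_0$ be a quasi-split form of $G$ over $k_0$. Suppose the Galois action on the based root datum preserves $\Xi$ and $\Sigma$, and lifts to a continuous action on $\Delta$ compatible with $\rho$ and $\omega$. Then $\mathscr L$ is the datum of $G_0/H_0$ for a $k_0$-subgroup scheme $H_0$.*

In characteristic zero, Theorem A(2) is Losev's theorem and Theorem D is the existence theorem of [BG]. We use neither.

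**Limits of the results.** The prime 2 must be excluded in general: the complex datum of $SL_2/N(T)$, with $\Xi=2\mathbb Z\alpha$, does not occur in characteristic 2. Its single colour would map $X$ to the plane of forms $ax^2+bxy+cy^2$, where $b$ is invariant. If $b\neq0$ on $X$, then $s_D/b$ has weight $\alpha\notin\Xi$. If $b=0$, then $H_{\rm red}$ lies in a Borel subgroup, and having only one colour forces $\Sigma=\emptyset$.

I do not claim that 3 must be inverted in Theorem A. Non-restricted spaces, such as quotients by Frobenius-twisted diagonals, have data that do not occur over $\mathbb C$. They are not classified here.

**Method.** We construct a moduli scheme over $R$ and show that it is an affine space, by bounding its tangent spaces at all primes. In characteristic zero, such moduli schemes are due to Alexeev and Brion [AB]. Using one representation for each colour is an idea of Cupit-Foutou [CF], and tangent spaces were computed in [CF, AC]. Those arguments use complete reducibility. We replace it by an integral version of the slice of Brion, Luna and Vust [BLV], and by a reduction of each tangent vector to a single colour.

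## 2. Luna's axioms

Say that $\alpha\in S$ *moves* $D$ if $\langle\omega_D,\alpha^\vee\rangle>0$. Let $S^0$ be the set of simple roots moving no colour. In any characteristic $\omega_D\ne0$, and taking divisors of eigenfunctions gives
$$\langle\lambda,\alpha^\vee\rangle=\sum_D\langle\rho_D,\lambda\rangle\langle\omega_D,\alpha^\vee\rangle\qquad(\lambda\in\Xi,\ \alpha\in S).\tag{1}$$
In particular $\Xi\perp S^0$. The *marks* of $\gamma\in\mathbb NS$ are the simple roots in its support that lie outside $S^0$. The following table uses Bourbaki's numbering.

| Row | Support | $\bar\sigma$ | Marks |
|---|---|---|---|
| 1 | $A_1$ | $\alpha_1$ or $2\alpha_1$ | $\alpha_1$ |
| 2* | $B_n\ (n\ge2)$, $D_n\ (n\ge3)$ | $2\varepsilon_1$ | $\alpha_1$ |
| 3* | $B_3$ | $\alpha_1+2\alpha_2+3\alpha_3$ | $\alpha_3$ |
| 4* | $G_2$ | $4\alpha_1+2\alpha_2$ | $\alpha_1$ |
| 5 | $C_n\ (n\ge3)$, $F_4$ | highest short root | $\alpha_2$, resp. $\alpha_4$ |
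| 6* | $A_1\times A_1$ | $\alpha+\alpha'$ | both |
| 7 | $A_n,B_n\ (n\ge2)$, $G_2$ | sum of the simple roots | the two ends |
| 8 | $C_n\ (n\ge3)$ | highest short root | $\alpha_1,\alpha_2$ |

By [Lu, BP] (see [Ti, §30]), Luna data are exactly the abstract data, with all $\omega_D$ dominant and nonzero, that satisfy (1) and the following axioms.

**(L1)** $\Sigma$ is a linearly independent set of primitive vectors of $\Xi$. Each $\sigma\in\Sigma$ equals an entry $\bar\sigma$ of the table with the indicated marks, or equals $\bar\sigma/2$ in a starred row. Write $\bar\Sigma=\{\bar\sigma:\sigma\in\Sigma\}$.

**(L2)** Each $\alpha\in S\setminus S^0$ has one of three types.

- Type $a$: $\alpha\in\Sigma$. It moves two colours, each with $\langle\omega_D,\alpha^\vee\rangle=1$.
- Type $2a$: $2\alpha\in\Sigma$. It moves one colour, of weight $2\varpi_\alpha$.
- Type $b$: otherwise. It moves one colour, of weight $\varpi_\alpha+\varpi_{\alpha'}$ if $\alpha+\alpha'\in\bar\Sigma$ is in row 6, and of weight $\varpi_\alpha$ if there is no such $\alpha'$.

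All roots moving a given colour have the same type, called the type of the colour.

**(L3)** Let $D$ have type $a$ and let $\sigma\in\Sigma$. Then $\langle\rho_D,\sigma\rangle=1$ if $\sigma$ is a simple root moving $D$, and $\langle\rho_D,\sigma\rangle\le0$ otherwise. If $2\alpha\in\Sigma$, then $\langle\sigma,\alpha^\vee\rangle\le0$ for $\sigma\ne2\alpha$.

The sufficiency of these axioms is used only in Theorem B.

## 3. Spherical spaces inside a torus bundle

In this section we fix only a lattice $\Xi\subset X^*(T)$ and a finite family $(\rho_D,\omega_D)$ satisfying (1), with $\omega_D$ dominant. We work over any ring $R=\mathbb Z[1/N]$ satisfying:

**(H)** The nonzero Chevalley structure constants of $G$, and the positive integers at most $\max\langle\omega_D,\alpha^\vee\rangle$, are units.

This holds in the setting of Theorem A. Fields $k$ are $R$-algebras, and we often omit base change from the notation.

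Let $V_D$ be the dual of the Weyl module of $G'$ with highest weight $\omega_D$. Let $\ell_D$ be the highest weight generator of that Weyl module, and $v_D\in V_D$ the dual lowest weight vector. Put $V=\bigoplus V_D$ and $v=(v_D)$. Grade $V$ by giving the weight $-\omega_D+\gamma$ of $V_D$ the *degree* $\gamma\in\mathbb NS$.

Let $P=LP_u\supset B$ be the parabolic subgroup with simple roots $S^0$, and let $\Psi$ be the set of roots of $P_u$. Write $e_\beta$ for the Chevalley root vectors.

**Lemma 1.** *Over $k$:*

(a) *A vector of $V_D$ killed by all $e_{-\alpha}$, $\alpha\in S$, is a multiple of $v_D$.*

(b) *For a positive root $\beta$, we have $e_\beta v_D\ne0$ if and only if a root in the support of $\beta$ moves $D$.*

*Proof.* (a) The map $w\mapsto f_w$, with $f_w(u)=\ell_D(uw)$, embeds $V_D$ in $k[U^-]$. By (H), the $e_{-\alpha}$ generate $\operatorname{Lie}U^-$. So $df_w=0$ for the given vector $w$.

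The function $s\mapsto f_w(\exp(se_{-\alpha})u)$ is a polynomial of degree at most $\langle\omega_D,\alpha^\vee\rangle$ with zero derivative. By (H) it is constant. The simple root subgroups generate $U^-$, so $f_w$ is constant.

(b) This is standard over $\mathbb C$, which also gives "only if". For "if", use induction on the height of $\beta$. The case of a simple root follows from (H). Otherwise, by (a) over $\mathbb C$, there is $\delta\in S$ with $e_{-\delta}e_\beta v_D\ne0$ over $\mathbb C$. This vector is a unit of $R$ times $e_{\beta-\delta}v_D$, which is nonzero over $k$ by induction. ∎

Thus
$$M:=V_0+\mathfrak g'v=V_0\oplus\bigoplus_{\beta\in\Psi}Re_\beta v$$
is a $U^-$-stable submodule and a direct summand of the $R$-module $V$. Choose a graded complement $C$.

Let $\mathbb P=\prod\mathbb P(V_D)$, a product of spaces of lines. Let $A=v+\bigoplus_{\gamma\neq0}V_\gamma$ be the chart where all $\ell_D\ne0$. The group $G$ acts on $\mathbb P$, and $P$ preserves $A$. A function $\phi$ on $A$ has *degree* $\gamma$ if $\phi(tx)=\gamma(t)\phi(x)$ for $t\in T$.

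**Lemma 2.** *The action map $G\times A\to\mathbb P$ is smooth and surjective, and $P_u\times(v+C)\to A$ is an isomorphism.*

*Proof.* If the complement of $GA$ in a geometric fibre were nonempty, it would contain a $TU^-$-fixed point. By Lemma 1(a), the only such point is $[v]\in A$.

The second map is a $T$-equivariant map of affine spaces with weights in $\mathbb NS\setminus0$, and it is an isomorphism on tangent spaces at the origin. The graded Nakayama lemma shows that it is an isomorphism. ∎

Put $Q=A/P_u\cong v+C$. Its tangent space at $v$ is $V/M$.

For $\lambda\in\Xi$, the line bundle $\mathcal L_\lambda=\boxtimes_D\mathcal O(\langle\rho_D,\lambda\rangle)$ on $\mathbb P$ has the rational section $z^\lambda=\prod\ell_D^{\langle\rho_D,\lambda\rangle}$. By (1), letting the centre of $G$ act by $\lambda$ gives a $G$-linearization for which $z^\lambda$ is a $B$-eigenvector of weight $\lambda$. Hence
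$$\mathcal T=\operatorname{Spec}_{\mathbb P}\bigoplus_{\lambda\in\Xi}\mathcal L_\lambda$$
is a $G$-equivariant torsor over $\mathbb P$ under the torus $Z=\operatorname{Spec}R[\Xi]$. The sections $z^\lambda$ identify $\mathcal T|_A$ with $A\times Z$.

Let $\Lambda$ be an $R$-algebra, and let $c\in Q(\Lambda)$ be a point at which all functions of degree outside $\Xi$ vanish. It defines a $T$-equivariant map $Z_\Lambda\to Q_\Lambda$, by $\phi\mapsto\phi(c)z^{-\deg\phi}$. Put
$$O_c=A\times_QZ\subset(A\times Z)_\Lambda .$$
This is a closed subscheme isomorphic to $(P_u\times Z)_\Lambda$.

Call $c$ *integrable* if $O_c=X_c\cap(A\times Z)$ for a $G$-stable closed subscheme $X_c\subset\mathcal T_\Lambda$. By Lemma 2, $X_c$ is then unique and smooth over $\Lambda$.

**Lemma 3.** *The integrable points form a $T$-stable closed subscheme of $Q$, and $X_{tc}\cong X_c$ for $t\in T$.*

*Proof.* Let $\Omega\subset G\times O_c$ be the open set of pairs $(g,y)$ with $gy\in A\times Z$. By descent along $G\times(A\times Z)\to\mathcal T$, the point $c$ is integrable exactly when the action map sends $\Omega$ into $O_c$.

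Now $\Omega$ is a principal open subset of $(G\times P_u\times Z)_\Lambda$, dense in every fibre. After clearing denominators, the condition says that certain elements of $\Lambda\otimes\mathcal O(G\times P_u\times Z)$ vanish. These elements depend polynomially on $c$, and $\mathcal O(G\times P_u\times Z)$ is a free $R$-module. So the condition is closed.

Finally, $O_{tc}$ is a translate of $O_c$ under $Z$, whose action commutes with $G$. ∎

Let $c$ be integrable over $R$ or $k$, and let $\Gamma_c$ be the monoid of degrees of homogeneous functions on $Q$ that are nonzero at $c$. Let $\mathcal F$ be a fan in $\operatorname{Hom}(\Xi,\mathbb Q)$ on which $\Gamma_c\le0$. Then $Z\to Q$ extends to the toric scheme $Z_{\mathcal F}$. The schematic closure $X_{c,\mathcal F}$ of $X_c$ in $\mathcal T\times^ZZ_{\mathcal F}$ is $G$-stable, and
$$X_{c,\mathcal F}|_A=A\times_QZ_{\mathcal F}\cong P_u\times Z_{\mathcal F}.\tag{2}$$

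**Proposition 4.** *If $c\in Q(k)$ is integrable, then $X_c$ is a spherical homogeneous space. Its open $B$-orbit is $O_c$, its lattice is $\Xi$, and its valuation cone is $\{\nu:\langle\nu,\Gamma_c\rangle\le0\}$.*

*Proof.* The set $O_c$ is $B$-stable and is a single $P_uT$-orbit, and its translates cover $X_c$. Its $B$-eigenfunctions are the multiples of the $z^\lambda$.

The centre on $\mathbb P$ of an invariant valuation $\nu$ is $G$-stable, so it meets $A$. Hence $\nu(z^{-\gamma})\ge0$ for $\gamma\in\Gamma_c$. Conversely, if $\langle\nu,\Gamma_c\rangle\le0$, then (2) for the ray of $\nu$ gives a $G$-stable divisor whose valuation lies on this ray. ∎

**Proposition 5.** *A spherical homogeneous space $X$ over $k$ with lattice $\Xi$ and colours $(\rho_D,\omega_D)$ is isomorphic to some $X_c$, with $D=\operatorname{div}\ell_D$ for every $D$.*

*Proof.* The translates of $s_D$ have no common zero and span a quotient of the Weyl module. They define a $G$-morphism $\varphi:X\to\mathbb P$. Since $X^\circ$ is affine, its complement is the union of the colours, so $\varphi^{-1}(A)=X^\circ$.

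Choose eigenfunctions $f_\lambda$ multiplicatively in $\lambda$. The rule $z^\lambda\mapsto f_\lambda$ trivializes $\varphi^*\mathcal L_\lambda$. This trivialization is equivariant, because two linearizations differ by a character of $G$ and both sections have weight $\lambda$. So $\varphi$ lifts to a $G$-morphism $\iota:X\to\mathcal T$.

By Lemma 2, $X^\circ=P_u\times Y$ with $Y=\varphi^{-1}(v+C)$, and $\mathcal O(Y)=\mathcal O(X^\circ)^{P_u}$ is an $L$-module. In a finite-dimensional $L$-submodule, take a weight vector maximizing the pairing with the sum of the positive coroots of $L$. It is $U$-fixed, so its weight lies in $\Xi\perp S^0$. The maximum is therefore zero. By symmetry under the Weyl group of $L$, all weights are orthogonal to $S^0$, so $U\cap L$ acts trivially.

Thus $\mathcal O(Y)=\mathcal O(X^\circ)^U=k[\Xi]$, and $\iota$ maps $X^\circ$ isomorphically onto some $O_c$. The translates of $A\times Z$ cover $\mathcal T$, so $\iota$ is a closed immersion. ∎

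**Lemma 6.** *If $w\in C_\gamma\otimes k$ and $c=v+\epsilon w$ is integrable over $k[\epsilon]/(\epsilon^2)$, then $U^-$ fixes the class of $w$ in $V/M$.*

*Proof.* An element $g\in U^-(k)$ fixes $(v,1)\in\mathcal T$. So $g(c,1)$ lies in $A\times Z$, hence in $O_c$. Write it as $(u(v+\epsilon z^{-\gamma}w),z)$ with $u\in P_u$, where $u\equiv1$ and $z\equiv1$ modulo $\epsilon$. Comparing coefficients of $\epsilon$ gives $gw-w\in M$. ∎

## 4. The moduli scheme is an affine space

Now fix a Luna datum, with $R$ as in Theorem A. For a colour $D$, let $V^D=\bigoplus_{E\ne D}V_E$, and let $M^D$ be the image of $M$ in $V^D$.

If $D$ has type $a$, omitting it does not change $S^0$. Lemma 2 for the remaining colours then gives an affine space $Q^D$ with tangent space $V^D/M^D$, and a projection $Q\to Q^D$.

Let $\mathcal M\subset Q$ be the closed subscheme of integrable points $c$ satisfying two conditions:

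- **(M1)** Every function on $Q$ of degree outside $\Xi\cap\mathbb Q_{\ge0}\Sigma$ vanishes at $c$.
- **(M2)** For $D$ of type $a$, every function on $Q^D$ of degree $\gamma$ with $\langle\rho_D,\gamma\rangle>0$ vanishes at $c$.

If $X$ has the given datum, the point $c$ of Proposition 5 lies in $\mathcal M$. Indeed, (M1) follows from Proposition 4. A function $\phi$ as in (M2) is regular along $D$ and restricts to $\phi(c)z^{-\gamma}$. Since $z^{-\gamma}$ has a pole along $D$, we get $\phi(c)=0$.

In particular $\mathcal M_{\mathbb C}\ne\emptyset$. The ideal of $\mathcal M$ is homogeneous, so $v\in\mathcal M(R)$. Let $\Theta_\gamma\subset(V/M)_\gamma\otimes k$ be the degree $\gamma$ part of the tangent space of $\mathcal M_k$ at $v$.

**Proposition 7.** *We have $\dim\Theta_\gamma\le1$, and $\Theta_\gamma=0$ unless $\gamma\in\bar\Sigma$.*

*Proof.* Suppose $\Theta_\gamma\ne0$. By (M1), $\gamma\in\Xi\cap\mathbb Q_{\ge0}\Sigma$, so $\gamma\perp S^0$. If $\gamma$ is a simple root, then $\dim(V/M)_\gamma$ is one less than the number of colours it moves, and (L2) gives the result. So assume $\gamma\notin S$.

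**Reduction to one colour.** Choose $\alpha\in S$ with $\langle\gamma,\alpha^\vee\rangle>0$. It is a mark of $\gamma$. By (1), it moves a colour $D$ with $\langle\rho_D,\gamma\rangle>0$.

We claim that $\Theta_\gamma$ maps to zero in $V^D/M^D$. For $D$ of type $a$ this is (M2). Otherwise the subgroup $SL_2$ attached to $\alpha$ fixes every $v_E$ with $E\ne D$, so it acts on $V^D/M^D$. By Lemma 6, a nonzero image would be a lowest weight vector of positive weight $\langle\gamma,\alpha^\vee\rangle$. This is impossible.

So each class in $\Theta_\gamma$ has a representative $w\in V_D$. Let $\Psi_D$ be the set of roots in $\Psi$ whose marks move only $D$, and put
$$I=\{\delta\in S:\gamma-\delta\in\Psi_D\}.$$
For $\delta\in S$, Lemma 6 gives $e_{-\delta}w\in M\cap V_D$. By Lemma 1(b), this vector is a multiple of $e_{\gamma-\delta}v$ if $\delta\in I$, and is zero otherwise. By Lemma 1(a), these vectors determine $w$. Therefore
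$$\dim\Theta_\gamma\le|I|,\qquad\text{and}\qquad\dim\Theta_\gamma\le|I|-1\ \text{ if }\gamma\in\Psi_D.\tag{3}$$
In particular $\Psi_D\ne\emptyset$, so $D$ is not of type $a$.

**Case 1: two roots $\alpha,\alpha'$ move $D$.** Since $\alpha+\alpha'\perp S^0$, neither is adjacent to a root of $S^0$. So $\Psi_D=\{\alpha,\alpha'\}$, and $\gamma$ has height two. By (1), $\gamma$ pairs positively with both roots. Hence $\gamma=\alpha+\alpha'\in\bar\Sigma$, and $\dim V_\gamma=1$.

In the remaining cases, $\Psi_D$ consists of the positive roots whose only mark is $\alpha$.

**Case 2: $\alpha$ is the only mark of $\gamma$.** The vectors supported in $S^0\cup\{\alpha\}$ and orthogonal to $S^0$ form a line. Since $\gamma\in\mathbb Q_{\ge0}\Sigma$, it is proportional to some $\bar\sigma\in\bar\Sigma$ in rows 1–5, with $\bar\sigma\ne\alpha$.

Suppose $\gamma$ is a root. Then it is the highest short root of $B_n$, $G_2$, $C_n$ or $F_4$. The set $I$ is respectively
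$$\{\alpha_n\},\quad\{\alpha_1\},\quad\{\alpha_1,\alpha_2\},\quad\{\alpha_3,\alpha_4\}.$$
By (3), the first two cases do not occur. In the last two, $\dim\Theta_\gamma\le1$ and $\gamma=\bar\sigma$.

Suppose $\gamma$ is not a root. For $\delta\in I\cap S^0$ we would have $\langle\gamma-\delta,\delta^\vee\rangle=-2$, making $\gamma$ a root. So $I=\{\alpha\}$ and $\dim\Theta_\gamma\le1$. Moreover $\gamma\le\theta+\alpha$, where $\theta$ is the highest root of the support.

In rows 1–4 we have $\bar\sigma=\theta+\alpha$, and any smaller positive multiple of $\bar\sigma$ in $\mathbb ZS$ is a root. So $\gamma=\bar\sigma$. In row 5 we would have $\gamma\ge2\bar\sigma$. This is impossible, since $\alpha$ has coefficient 4 in $2\bar\sigma$ and coefficient 3 in $\theta+\alpha$.

**Case 3: $\gamma$ has another mark $\delta$.** Then $I=\{\delta\}$, so $\dim\Theta_\gamma\le1$ and $\gamma=\beta+\delta$ with $\beta\in\Psi_D$. We may assume that $e_{-\delta}w=e_\beta v$. For a simple root $\eta\perp\delta$ we get $e_{-\eta}e_\beta v=e_{-\delta}e_{-\eta}w=0$. By Lemma 1(b) and (H),
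$$\beta-\eta\notin\Psi\quad\text{for all simple }\eta\perp\delta.\tag{4}$$
By Lemma 1(a), some $e_{-\eta}$ does not kill $e_\beta v$. So $\delta$ is adjacent to the support of $\beta$, and $\gamma$ is a root. We show that $\gamma$, with its marks, is in row 7 or row 8.

- If $\beta=\alpha$, it is in row 7.
- Suppose $\beta\ne\alpha$ and $\delta$ is adjacent to $\alpha$. Dynkin diagrams have no cycles, so $\delta$, and hence $\beta$, is orthogonal to the other simple roots in the support of $\beta$. Also $\langle\beta,\alpha^\vee\rangle>-\langle\delta,\alpha^\vee\rangle\ge1$. The only such dominant root is the highest root of $C_m$, with $\alpha=\alpha_1$. So $\gamma$ is in row 8.
- Suppose $\beta\neq\alpha$ and $\delta\perp\alpha$. Then $\beta-\alpha$ is a root, and it has no marks by (4). So $\alpha$ and $\delta$ have coefficient 1 in $\gamma$, and $\langle\alpha,\gamma^\vee\rangle+\langle\delta,\gamma^\vee\rangle=2$. The support is not $G_2$, so the first term is at most 2, and $\gamma$ is dominant on its support. A dominant root pairing positively with a simple root of coefficient 1 is the sum of the simple roots of $A_n$ or $B_n$. Both $\gamma-\alpha$ and $\gamma-\delta$ are roots, so the marks are the ends. This is row 7.

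Finally, write $\gamma$ as a positive combination of elements of $\bar\Sigma$. Each of them is orthogonal to $S^0$, so its support contains every root of $S^0$ adjacent to that support. If one of them has both marks, it has the same support as $\gamma$, and it equals $\gamma$ by the table.

Otherwise each of $\alpha,\delta$ is the only mark of one of these elements, whose support is that of $\gamma$ with the other mark removed. Let $n$ be the size of the support of $\gamma$. If $n\ge3$, one of these supports is $A_{n-1}$ marked at an end, or $C_{n-1}$ marked at $\alpha_1$. Neither is in the table. If $n=2$, then $2\alpha\in\Sigma$, so $\langle\gamma,\alpha^\vee\rangle$ is even by (1). But $0<\langle\alpha+\delta,\alpha^\vee\rangle<2$. Hence $\gamma\in\bar\Sigma$. ∎

**Theorem 8.** *The ring $\mathcal O(\mathcal M)$ is a polynomial ring $R[t_\sigma:\sigma\in\bar\Sigma]$, with $\deg t_\sigma=\sigma$.*

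*Proof.* Let $\mathfrak m$ be the ideal of $v$ in $\mathcal O(\mathcal M)$. Each $(\mathfrak m/\mathfrak m^2)_\gamma$ is a finitely generated module over the principal ideal domain $R$, and its geometric fibres are dual to the spaces $\Theta_\gamma$. By Proposition 7, it is cyclic, and it vanishes for $\gamma\notin\bar\Sigma$. So there is a graded surjection $R[t_\sigma]\to\mathcal O(\mathcal M)$.

The complex space with the given datum yields a point $c\in\mathcal M(\mathbb C)$. By Proposition 4, $\Gamma_c$ has rank $|\Sigma|$, so the orbit $Tc$ has dimension $|\Sigma|$. The kernel of the surjection therefore vanishes over $\mathbb C$. Being torsion-free, it is zero. ∎

## 5. Proofs of Theorems A and D

Let $\mathcal M^\circ\subset\mathcal M$ be the open set where all $t_\sigma$ are invertible. It is a torsor under the torus with character group $\mathbb Z\bar\Sigma$, which is a quotient of $T$.

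**Lemma 9.** *For $c\in\mathcal M^\circ(k)$, the space $X_c$ has datum $\mathscr L$.*

*Proof.* We have $\Gamma_c=\mathbb N\bar\Sigma$, so Proposition 4 gives the required $\Xi$ and $\Sigma$.

Write $\operatorname{div}\ell_D=\sum_Em_{DE}E$, where $E$ runs over the actual colours of $X_c$. Every $E$ occurs for some $D$, and
$$\omega_D=\sum_E m_{DE}\,\omega_E,\qquad\rho_E=\sum_D m_{DE}\,\rho_D.$$
It suffices to show that the divisors $\operatorname{div}\ell_D$ are prime and distinct.

For a section $s$, put $y_\alpha(s)=e_{-\alpha}s/s$. This turns products into sums, and $y_\alpha(s_E)=0$ unless $\alpha$ moves $E$. For $\sigma\in\bar\Sigma$ in row 1 or row 6, the functions of degree $\sigma$ on $Q_k$ form a line. A computation in $SL_2$ or $SL_2\times SL_2$ shows that this line is spanned by
$$h_\sigma=\begin{cases}y_\alpha(\ell_D)-y_\alpha(\ell_{D'})&\text{if }\sigma=\alpha,\\ e_{-\alpha'}\,y_\alpha(\ell_D)&\text{if }\sigma=\alpha+\alpha',\\ 2e_{-\alpha}\,y_\alpha(\ell_D)+y_\alpha(\ell_D)^2&\text{if }\sigma=2\alpha.\end{cases}$$
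Here $D$, and $D'$ in the first case, are the elements of $\Delta$ moved by $\alpha$. Since $t_\sigma(c)\ne0$, the restriction of $h_\sigma$ to $X_c$ is a nonzero multiple of $z^{-\sigma}$.

Suppose $E$ occurs for two distinct $D,D'$, and let $\alpha$ move $E$. Then $\alpha\in\Sigma$ and $y_\alpha(\ell_D)=y_\alpha(s_E)=y_\alpha(\ell_{D'})$. So $h_\alpha=0$ on $X_c$, a contradiction. Thus each $E$ occurs for only one $D$. We check primality by type.

- Let $D$ have type $a$, and let $E$ occur for $D$. For each $\alpha$ moving $D$, the function $z^{-\alpha}$, and hence $h_\alpha$, has a pole along $E$. So $\alpha$ moves $E$. This forces $\omega_E=\omega_D$.
- If $\omega_D=\varpi_\alpha$, the divisor cannot decompose.
- If $\omega_D=\varpi_\alpha+\varpi_{\alpha'}$ has type $b$, a factorization $\ell_D=s_Es_{E'}$ gives $h_{\alpha+\alpha'}=0$.
- If $\omega_D=2\varpi_\alpha$, a factorization gives $h_{2\alpha}=-(y_\alpha(s_E)-y_\alpha(s_{E'}))^2$. Then $z^{-2\alpha}$ is a square, contradicting the primitivity of $2\alpha$ in $\Xi$. ∎

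*Proof of Theorem A.* (1) Let $c\in\mathcal M^\circ(R)$ be the point where all $t_\sigma=1$, and put $\mathcal X=X_c$. It is smooth and quasi-projective, has the section $(c,1)$, and has the required fibres by Lemma 9. The orbit map $G_R\to\mathcal X$ is faithfully flat on each fibre, hence faithfully flat. So the stabilizer $\mathcal H$ is flat and $\mathcal X=G_R/\mathcal H$.

(2) Any space over $k$ with datum $\mathscr L$ is $X_{c'}$ for some $c'\in\mathcal M(k)$. By Proposition 4, $\Gamma_{c'}$ spans the cone of $\Sigma$, so $c'\in\mathcal M^\circ(k)=T(k)c$. Now apply Lemma 3.

(3) Put $\mathcal X_{\mathcal F}=X_{c,\mathcal F}$. It is covered by translates of the chart (2), which meets no colour. So it is flat, and its geometric fibres are the toroidal embeddings with fan $\mathcal F$. If $\mathcal F$ is regular, it is smooth and its boundary has relative simple normal crossings.

If $\mathcal F$ has support $\mathcal V$, the toric morphism $Z_{\mathcal F}\to\mathcal M$ is proper. By (2) and descent, $\mathcal X_{\mathcal F}\to\mathbb P$ is proper. If moreover $Z_{\mathcal F}$ is quasi-projective, then so is $\mathcal T\times^ZZ_{\mathcal F}$, and $\mathcal X_{\mathcal F}$ is projective. Wonderful varieties are the case where $\Sigma$ is a basis of $\Xi$ and $\mathcal F$ consists of the faces of $\mathcal V$ [Ti, §30]. ∎

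*Proof of Theorem D.* The group $G_0$ is the twist of $G$ by pinned automorphisms. Over the separable closure, the Galois group acts semilinearly on $V$, permuting the $v_D$ as prescribed. It therefore acts on $\mathcal T$, $Q$ and $\mathcal M$, whose definitions do not involve the choice of $C$.

The resulting form of $\mathcal M^\circ$ is a torsor under a torus whose character group has the Galois-stable basis $\bar\Sigma$. By Hilbert's Theorem 90 it has a $k_0$-point $c$. So $X_c$ descends to $k_0$.

The fibre of $A\to Q$ over $c$ is a torsor under the unipotent radical of a parabolic subgroup of $G_0$. This unipotent group is split, so the fibre has a $k_0$-point $x$. Take $H_0$ to be the stabilizer of $(x,1)\in X_c$. ∎

## 6. Proof of Theorem B

Let $p\nmid N_G$, and let $X$ be a spherical homogeneous space over $k$. If $\alpha$ moves $D$, the map $P_\alpha\times^BD\to X$ has degree $\langle\omega_D,\alpha^\vee\rangle$, where $P_\alpha$ is the minimal parabolic subgroup. Let $q_{D,\alpha}$ be its inseparable degree. Let $\Sigma'$ consist of the primitive elements of $\mathbb ZS\cap\Xi[1/p]$ on the rays of $\Sigma$. We use the following results of Knop.

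**(K1)** Each element of $\Sigma'$ is an entry of the table, or half a starred entry, with the indicated marks, or else is $\alpha+p^i\alpha'$ with $\alpha\perp\alpha'$ and $i>0$. Distinct elements have nonpositive inner product. See [K2, Theorems 2.3 and 4.5] and [K1, §§6–7].

**(K2)** A root $\alpha\in S\setminus S^0$ moves two colours, each with separable degree 1, if $\alpha\in\Sigma'$. It moves one colour with separable degree 2 if $2\alpha\in\Sigma'$, and one colour with separable degree 1 otherwise. These are the types $a$, $2a$ and $b$. Two distinct roots moving the same colour are both of type $a$ or both of type $b$. Two roots of type $b$ move the same colour exactly when they are orthogonal and form the support of an element of $\Sigma'$. See [K1, §§2 and 5].

**(K3)** For $D$ of type $a$, we have $\langle\rho_D,\alpha\rangle=1/q_{D,\alpha}$ if $\alpha$ moves $D$, and $\rho_D\le0$ on the other elements of $\Sigma'$. See [K1, Propositions 2.3 and 6.5].

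By (K2), $X$ is restricted exactly when all $q_{D,\alpha}=1$. Assume this. Then (H) holds over $\mathbb Z[1/N_G]$, so $X\cong X_c$ by Proposition 5. We must remove the powers of $p$ from Knop's normalization.

Fix $\sigma'\in\Sigma'$. By Proposition 4, it spans an extremal ray of the cone of $\Gamma_c$. Let $\gamma=n\sigma'$ be the smallest nonzero element of $\Gamma_c$ on this ray. The closure of $Tc$ is $\operatorname{Spec}k[\Gamma_c]$ and consists of integrable points. Since $\gamma$ is indecomposable, this closure has a nonzero tangent vector $w$ of degree $\gamma$ at $v$.

By Lemmas 1(a) and 6, some $e_{-\delta}w$ is a nonzero element of $M$. So $\gamma$ is a simple root or a sum of two positive roots. This excludes $\sigma'=\alpha+p^i\alpha'$.

It also gives $p\nmid n$. This is clear if $\gamma$ is simple or if the two roots lie in different components. Otherwise, normalize the short roots to have length 1. Then $|\gamma|\le2\sqrt2<3$, or $|\gamma|\le2\sqrt3<5$ in type $G_2$, while $|\sigma'|\ge1$.

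Both $n\sigma'$ and a $p$-power multiple of $\sigma'$ lie in $\Xi$, so $\sigma'\in\Xi$. The element of $\Sigma$ on this ray is therefore $\bar\sigma/m$ for a table entry $\bar\sigma$ and an integer $m\geq 1$.

Outside row 1, some simple coroot takes the value 1 on $\bar\sigma$ in the unstarred rows, and the value 2 in the starred rows. So $m=1$, respectively $m\le2$. In row 1, a colour moved by $\alpha$ has $\langle\rho_D,\alpha\rangle=1$, by (K3) or (1). Also $\alpha\notin\Xi$ if $2\alpha\in\Sigma'$. So $m=1$ there too.

Vectors in $\mathbb NS\setminus0$ with pairwise nonpositive inner products are linearly independent. This proves (L1). Axioms (L2) and (L3) now follow from (K1)–(K3). Note that three roots of type $b$ cannot move one colour, since $\alpha+\alpha'$ and $\alpha+\alpha''$ would have positive inner product.

So the datum of $X$ is a Luna datum. Conversely, a space with a Luna datum is restricted, since $p>2$. Theorem A gives the bijection.

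For the last assertion, $H$ is smooth with $\mathfrak g=\mathfrak h+\mathfrak b$ exactly when the orbit map $B\to X$ at $x=1H$ is smooth. In that case the map $P_\alpha\to X$, $g\mapsto g^{-1}x$, is smooth, so the preimage of $D$ is reduced. Its quotient by $B$ is the fibre of $P_\alpha\times^BD\to X$ over $x\in X^\circ$. Hence $q_{D,\alpha}=1$, and $X$ is restricted.

For restricted $X$ we have $X^\circ\cong P_u\times Z$. So the orbit map is smooth exactly when $T\to Z$ is smooth, that is, when $X^*(T)/\Xi$ has no $p$-torsion. ∎

## 7. Proof of Theorem C

A normal variety in characteristic $p$ is *globally F-regular* if for every effective divisor $E$ the map $\mathcal O\to F^e_*\mathcal O(E)$ splits for some, hence all large, $e$. We use three known facts.

- Flag varieties $G/P$ are globally F-regular [LRT].
- It suffices to check one divisor $E$ whose complement is smooth and affine [SS, Theorem 3.9].
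- On a projective globally F-regular variety, nef line bundles have no higher cohomology [Sm, §4].

*Proof of (1).* First let $\mathcal X_{\mathcal F}$ be smooth and projective. Let $Y$ be a geometric fibre of positive characteristic, with boundary $\partial$ and projection $\varphi:Y\to\mathbb P$. As in [BI], we extend a splitting from a closed orbit. Passing to a high power of Frobenius avoids any bound on $p$.

Over $\mathbb C$, Brion [Br, §4] shows that $-K\sim\partial+\sum m_DD$ with all $m_D\ge1$. A line bundle on $\mathcal X_{\mathcal F}$ that is trivial over $\mathbb C$ is trivial, because the fibres are geometrically integral and $R$ is principal. Hence
$$\mathcal O_Y(-K_Y-\partial)\cong\varphi^*\mathcal A,\qquad\mathcal A=\boxtimes_D\mathcal O(m_D),$$
and $\mathcal A$ is ample on $\mathbb P$.

Let $O\subset Y$ be a closed orbit. By (2), it is a transversal intersection of boundary divisors and meets no other boundary divisor. Also $\varphi$ embeds it in $\mathbb P$ as the flag variety $G/P^-$. By adjunction, $\mathcal A|_O\cong\mathcal O(-K_O)$.

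For large $q=p^e$, there is a section $\tau$ of $\mathcal A^{q-1}|_O$ that defines a splitting of $F^e$ on $O$ and is divisible by $\prod\ell_D$. By Serre vanishing, for large $q$ the quotient $\tau/\prod\ell_D$ extends to $\mathbb P$. So $\tau$ extends to a section $\tilde\tau$ of $\mathcal A^{q-1}$ divisible by $\prod\ell_D$.

Let $s_\partial$ be the equation of the boundary. The section $s_\partial^{q-1}\varphi^*\tilde\tau$ of $\mathcal O((1-q)K_Y)$ defines a map $\psi:F^e_*\mathcal O_Y\to\mathcal O_Y$. Choose local coordinates $x_1,\dots,x_n$ at a point of $O$, with $s_\partial=x_1\cdots x_r$. The coefficient of $(x_1\cdots x_n)^{q-1}$ in our section equals the coefficient of $(x_{r+1}\cdots x_n)^{q-1}$ in $\tau$, which is nonzero. Thus $\psi(1)$ is a nonzero constant.

The section vanishes on every colour and every boundary divisor, and the complement of these divisors is the smooth affine variety $X^\circ$. So $Y$ is globally F-regular.

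For an arbitrary normal embedding, the union of the orbits of codimension at most one is an open subset of such a $Y$, by Luna–Vust theory [K0]. Global F-regularity passes to open subsets, and it extends across codimension two on normal varieties. ∎

*Proof of (2).* Embed the given affine variety as a closed subvariety of a $G$-module, and take its projective closure. Choose a smooth projective $\mathcal X_{\mathcal F}$ whose complex fibre dominates this closure. The hyperplane at infinity pulls back to an effective combination $D_\infty$ of boundary divisors. Extend $D_\infty$ over $R$ with the same coefficients.

In any geometric fibre, the $B$-eigensections of $\mathcal O(nD_\infty)$ are the multiples of the $z^\lambda$ with $\lambda$ in
$$\Pi_n=\{\lambda\in\Xi:\operatorname{div}z^\lambda+nD_\infty\ge0\}.$$
This set does not depend on the fibre.

Over $\mathbb C$, the bundle $\mathcal O(D_\infty)$ is globally generated. By complete reducibility, for each closed orbit some eigensection is nonzero on that orbit. This is a condition on the coefficients of its divisor, so it holds in every fibre. The base locus is closed and $G$-stable, so $\mathcal O(D_\infty)$ is globally generated on every fibre.

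By (1), the higher cohomology of $\mathcal O(nD_\infty)$, $n\ge0$, vanishes on the closed fibres. Hence $W_n=H^0(\mathcal X_{\mathcal F},\mathcal O(nD_\infty))$ is free over $R$ and commutes with base change. In particular $\mathcal O(D_\infty)$ is globally generated over $R$.

It follows that
$$W=\bigcup_nW_n=\mathcal O(\mathcal X_{\mathcal F}\setminus D_\infty)$$
is a flat, finitely generated $R$-algebra whose formation commutes with base change. Its spectrum is a model of the given variety.

Each $W_k$ is a normal domain, of dimension $\dim\mathcal X_k$ by flatness. The proper map $(\mathcal X_{\mathcal F}\setminus D_\infty)_k\to\operatorname{Spec}W_k$ is its own Stein factorization and is generically finite, so it is birational. Thus $\operatorname{Spec}W_k$ is an embedding of $\mathcal X_k$, with weight monoid $\bigcup\Pi_n$.

Finally, by Grosshans [Gr], the graded module of the height filtration of $W_n\otimes k$ embeds in $\bigoplus_{\lambda\in\Pi_n}\nabla(\lambda)$, where $\nabla(\lambda)$ is the dual Weyl module. The two dimensions agree, since they agree over $\mathbb C$. So each $W_n\otimes k$ has a good filtration, and hence so does their union $W_k$. ∎
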